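\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\id{\mathrm{id}}
\def\sv{\mathsf{v}}
\def\sh{\mathsf{h}}
\def\be{\mathbf{e}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{conj}{Conjecture}
\newtheorem{quest}{Question}

\title{Smooth Riemannian two-spheres with only hyperbolic closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $C^\infty$ Riemannian metric on the two-sphere, and on every other closed surface, all of whose closed geodesics are hyperbolic. Thus Long's conjecture on elliptic closed geodesics fails already for Riemannian metrics. The proof combines an infinitely renormalizable area preserving map with the insertion of spherical lunes of large angle. The lunes supply enough conjugate points to prescribe a return map by varying only the metric, and they keep the remaining closed geodesics hyperbolic.
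\end{abstract}

\section{Introduction}
Let $(M,g)$ be a closed Riemannian surface. Its unit tangent bundle carries a contact form $\lambda_g$ whose Reeb flow is the geodesic flow. The linearized Poincar\'e map of a closed geodesic is a conjugacy class in $SL(2,\R)$. The geodesic is \emph{elliptic} if the eigenvalues lie on the unit circle, the values $\pm1$ being allowed, and \emph{hyperbolic} otherwise.

In negative curvature every closed geodesic is hyperbolic. The question whether this can happen on the sphere goes back to Poincar\'e \cite{Po}, who argued that every convex surface has an elliptic simple closed geodesic. Grjuntal' \cite{Gr} found convex surfaces whose \emph{simple} closed geodesics are all hyperbolic. This left the possibility that some closed geodesic, perhaps a very long one, is always elliptic.

\subsection{Elliptic closed geodesics on $S^2$}
Elliptic closed geodesics exist under pinching conditions on the curvature, by work of Ballmann, Thorbergsson and Ziller \cite{BTZ}. More generally, dynamically convex contact forms on the unit tangent bundle $\R P^3$ have elliptic Reeb orbits, by Hryniewicz and Salom\~ao \cite{HS} and Abreu and Macarini \cite{AM}. Using embedded contact homology, Ferreira obtained the following criterion.

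\begin{theorem}[Theorem 1.4 in \cite{Fe}]
Suppose that a nondegenerate tight contact form on $\R P^3$ is linearly positive and has no contractible orbit of Conley--Zehnder index $2$. Then it has an elliptic orbit of index $1$.
\end{theorem}

Without any such hypothesis there is a density result, due to Contreras and Oliveira. See \cite{CM} for other surfaces.

\begin{theorem}[\cite{CO}]
The Riemannian metrics on $S^2$ with an elliptic closed geodesic are dense in the $C^2$ topology.
\end{theorem}

Flows without elliptic orbits have also been studied as a possible case in their own right, most recently in \cite{AS,Sh}. The general expectation, which is one of the motivations of \cite{Fe}, was stated by Long.

\begin{conj}[Conjecture 5 in \cite{Lo}]
Every Finsler metric on $S^2$ has an elliptic closed geodesic.
\end{conj}

Our main result is the following.

\begin{theorem}\label{main}
Every closed surface, in particular $S^2$, admits a $C^\infty$ Riemannian metric all of whose closed geodesics are hyperbolic.
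\end{theorem}

\begin{cor}
Long's conjecture is false for bumpy Riemannian metrics. In particular, there is a Riemannian metric $g$ on $S^2$ such that the tight contact form $\lambda_g$ on $\R P^3$ is nondegenerate and has no elliptic Reeb orbit.
\end{cor}

\begin{rmk}
Theorem \ref{main} has content for the sphere, the projective plane, the torus and the Klein bottle. Our metrics have curvature of both signs and have closed geodesics of index $0$, so they are outside the scope of \cite{BTZ,HS,AM,Fe}.
\end{rmk}

The construction does not answer the following question.

\begin{quest}
Can the smooth metric on $S^2$ in Theorem \ref{main} be chosen positively curved, or real analytic?
\end{quest}

\subsection{Return maps and conjugate points}
We start from an example of Osserman, which underlies the chaotic geodesic flows of Donnay \cite{Do} and Burns and Gerber \cite{BG}: a hyperbolic pair of pants with three round hemispheres attached. Its closed geodesics are hyperbolic, except for the three equators, along which the metric is not smooth. In the smooth versions these equators are degenerate. We remove them in three steps.

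In Section \ref{secmap} we build a smooth area preserving map of the plane which has only hyperbolic periodic points and looks, from far away, like the return map of an equator. Its building block uses Katok's slowing down of a saddle \cite{Ka} and the blow-up of a saddle as in \cite{Pr,BT}. Infinitely many copies are nested, as in the dissipative examples of \cite{GST}. To make the limit smooth we use an idea from \cite{Tu,BT}: after a long hyperbolic stretch, a tiny shear has an effect of order one on a small disc.

In Section \ref{secpot} we show that a return map can be prescribed by changing the metric along a geodesic with sufficiently many conjugate points. As in Guillemin's work on Zoll metrics \cite{Gu}, the tools are the Radon transform and the Nash--Moser theorem.

The equators in the smooth examples of \cite{Do,BG} have no conjugate points, and a change of the metric acts on all geodesics through its support. These are the specifically Riemannian difficulties. In Section \ref{secmetric} we replace each hemisphere by a slightly deformed spherical lune of angle $(2m+1)\pi$. The equator then acquires as many conjugate points as we wish, and the other closed geodesics remain hyperbolic in a way that survives the later changes.

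\section{Quick review on hyperbolicity}
\subsection{Positive matrices}
The \emph{transfer matrix} of a geodesic segment sends the initial value of $(J,\dot J)$ to its final value, where $\ddot J+KJ=0$. For a closed geodesic it is the linearized Poincar\'e map, up to sign. For $K=-1$ and length $\tau$ it equals
$$A_\tau=\begin{pmatrix}\cosh\tau&\sinh\tau\\ \sinh\tau&\cosh\tau\end{pmatrix},$$
and for $K=1$ and length $\pi$ it equals $-I$.

We call a matrix in $SL(2,\R)$ \emph{nonnegative} (resp.\ \emph{positive}) if, up to an overall sign, its entries are nonnegative (resp.\ positive). A product of nonnegative matrices with at least one positive factor is positive. A positive matrix is hyperbolic, because the product of its diagonal entries exceeds $1$. Reversing a segment exchanges the diagonal entries and so preserves positivity.

\subsection{Area preserving maps}
Let $B_R\subset\R^2$ be the closed disc of radius $R$ about the origin. We write $X_H=(H_y,-H_x)$ and use symplectic polar coordinates $x+iy=\sqrt{2\rho}\,e^{i\theta}$. The \emph{rescaling} of a map $g$ by $\sigma>0$ is $(g)_\sigma(z)=\sigma g(z/\sigma)$. An area preserving map $g$ which is $C^1$-close to the identity has a generating function $S$, defined by
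\begin{equation}\label{gen}
g(z)-z=X_S\big((z+g(z))/2\big).
\end{equation}
We use freely Moser's theorem on area forms and the connectedness of the group of compactly supported area preserving diffeomorphisms of an open disc.

\begin{lemma}\label{tower}
Let $f$ be a diffeomorphism, let $U_j=f^j(U_0)$, $0\le j<Q$, be disjoint discs, and let $g_j$ be a diffeomorphism supported in $U_j$. Let $\hat g_j$ be $g_j$ transported to $U_{Q-1}$ by $f^{Q-1-j}$. Then $g_{Q-1}\cdots g_0f$ is conjugate to $\hat g_{Q-1}\cdots\hat g_0f$ by a diffeomorphism supported in $U_0\cup\dots\cup U_{Q-2}$.
\end{lemma}
\begin{proof}
Conjugation by $g_0^{-1}$ gives $g_{Q-1}\cdots g_1(fg_0f^{-1})f$, which moves $g_0$ to $U_1$. Repeat this along the discs.
\end{proof}

\subsection{Slowing down a saddle}
On the cone $(\R^2\setminus0)/\pm1$, with coordinates $(u,s)$, put $\varrho=(u^2+s^2)/4$ and $\theta=2\arg(u+is)$. Then $du\wedge ds=d\varrho\wedge d\theta$, and $\kappa\varrho\sin\theta=\kappa us/2$ generates a linear saddle.

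A \emph{profile} is a smooth convex function $\psi\colon(\rho_0,\infty)\to(0,\infty)$ which tends to $0$ at $\rho_0$ and is eventually affine of slope $\kappa$. To \emph{slow down} the saddle, define $\rho$ by $\kappa\varrho=\psi(\rho)$ and replace the area form by $d\rho\wedge d\theta$. The Hamiltonian becomes $\psi(\rho)\sin\theta$. Its vector field is the old one multiplied by $\psi'/\kappa$, a positive nondecreasing function of $\varrho$. The change can be confined to any neighborhood of the vertex.

If $\rho_0=0$ and $\psi$ is a multiple of $\rho^{3/2}$ near $0$, the flow extends smoothly over the point $\rho=0$, since $\rho^{3/2}\sin\theta$ is a cubic polynomial in $x,y$. If $\psi$ extends smoothly with a simple zero at $\rho_0$, the flow extends to the circle $\rho=\rho_0$. Its only periodic points on this circle are two hyperbolic fixed points.

\begin{lemma}[cf.\ \cite{Ka}]\label{katok}
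On the cone, the slowed flow strictly increases the quadratic form $du^2-ds^2$ on nonzero tangent vectors.
\end{lemma}
\begin{proof}
The flow is $\dot u=qu$, $\dot s=-qs$, where $q=q(u^2+s^2)$ satisfies $q>0$ and $q'\ge0$. A solution $(\xi,\eta)$ of the linearized equation satisfies
$$\tfrac12\tfrac{d}{dt}(\xi^2-\eta^2)=q(\xi^2+\eta^2)+2q'(u\xi+s\eta)^2 .\qedhere$$
\end{proof}

A linear map which strictly increases a quadratic form has no eigenvalue of modulus one.

\section{A map with only hyperbolic periodic points}\label{secmap}
All diffeomorphisms in this section are smooth and preserve area. Let $Z^\sigma$ be the time-$\sigma$ map of $\rho^{3/2}\sin\theta$, where it is defined, and let $Z=Z^1$. By homogeneity, $(Z^\sigma)_\sigma=Z$.

\subsection{Period tripling}
The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ acts on the flat sphere $T^2/\pm1$. It fixes one of the four cone points and permutes the other three cyclically. In eigencoordinates at these points it is the time-one map of a linear saddle. Slow it down at all four points, with the same profile at the three permuted ones. We call the result a \emph{pillowcase map}. By Lemma \ref{katok}, its periodic points off the four vertices are hyperbolic.

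\begin{lemma}\label{block}
There are a disc $\Delta=\{\rho\le\rho_0\}\subset B_{1/2}$, numbers $0<\lambda<b/10$, and a smooth family of diffeomorphisms $K^\sigma$, $0\le\sigma\le\lambda$, supported in $B_{3/5}$, such that $F^\sigma=K^\sigma Z^\sigma$ has the following properties for $\sigma>0$.
\begin{enumerate}[label=(\alph*)]
\item Outside $\Delta$ it is the time-one map of $\sigma\psi_1(\rho)\sin\theta$. Here $\psi_1$ is convex on $[\rho_0,\infty)$, has a simple zero at $\rho_0$, and equals $\rho^{3/2}$ for $\rho\ge1/8$.
\item On $\Delta$ it is a pillowcase map, with the fixed vertex replaced by $\partial\Delta$. The other vertices form the orbit of $0$.
\item On $B_b$, the maps $F^\sigma$ and $(F^\sigma)^2$ are horizontal translations, and $(F^\sigma)^3=Z$. The disc $B_b$ and its two translates are disjoint and lie in the interior of $\Delta$. Moreover $Z^{\pm1}(B_{b/2})\subset B_b$.
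\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\psi_1$ as in (a), affine near $\rho_0$. At the three permuted vertices use a profile equal to $\frac13\rho^{3/2}$ near $0$. At the fixed vertex, with coordinates $(\rho',\theta')$, use a profile $\psi_0$ which is flat at $\rho'=0$ and has $\psi_0''>0$ for small $\rho'>0$. Add the three vertices and the circle $\rho'=0$. We obtain a closed disc, whose area equals that of $\Delta$ if the size of the torus is chosen suitably.

Identify this disc with $\Delta$, preserving area, so that $(\rho',\theta')=(\rho_0-\rho,-\theta)$ near the boundary. We may prescribe the germs of the identification at the three vertices. Send the first vertex to $0$ by its Cartesian chart, and choose the other two germs so that (c) holds for a small $b$.

Extend $\psi_0$ by zero to $\rho'\le0$. Continue $\psi_1$ affinely past $\rho_0$ and cut it off inside the collar, where $\psi_0''>0$. Near $\partial\Delta$ and outside $\Delta$ use the Hamiltonian
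$$\big(\sigma\psi_1(\rho)-\psi_0(\rho_0-\rho)\big)\sin\theta .$$
For small $\sigma>0$ the function $\psi_0(\rho')-\sigma\psi_1(\rho_0-\rho')$ is a profile with a simple zero. This defines $F^\sigma$, and we put $K^\sigma=F^\sigma(Z^\sigma)^{-1}$.
\end{proof}

Suppose that a map has a periodic point at $0$ whose return map is $(Z)_s$ on $B_{bs}$. Composing on the left with $(K^\sigma)_{s\sigma}$ changes the return map to $(F^\sigma)_{s\sigma}$. We call this an \emph{insertion}. It creates a periodic disc $s\sigma\Delta$ and triples the period of $0$. By (c) it can be repeated.

\begin{lemma}\label{finite}
After finitely many insertions in $F^\sigma$, all periodic points in $\Delta$ outside the orbit of $0$ are hyperbolic.
\end{lemma}
\begin{proof}
Consider the return map to one of the nested discs, in its own coordinates. Outside the next disc, the next insertion replaces $\rho^{3/2}$ in the Hamiltonian by a convex function $\tilde\psi=\sigma'^3\psi_1(\rho/\sigma'^2)$. By Lemma \ref{tower}, this is conjugate to using $\tilde\psi/3$ at each of the three vertices. So between consecutive discs the return map is a pillowcase map. The boundary circles contain only hyperbolic periodic points.
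\end{proof}

Infinitely many insertions would remove the last degenerate orbit, but the limit would not be smooth. We shall instead produce each insertion as the accumulated effect of many very small perturbations.

\subsection{Words in shears}
By a \emph{commutator} we mean a map $c=\sv\sh\sv^{-1}\sh^{-1}$, where
$$\sv(x,y)=(x,y+\varphi_1(x)),\qquad \sh(x,y)=(x+\varphi_2(y),y),$$
the $\varphi_i$ are supported in $[-1,1]$, and $|\varphi_i|\le1$. It is supported in $[-2,2]^2$.

We consider families depending on a large integer $N$. The estimates below hold for each fixed $r$ as $N\to\infty$, uniformly in the other data. An \emph{$N$-letter} is one of the following:
\begin{itemize}
\item a commutator with $\|\varphi_i\|_{C^r}\le e^{o(N)}$ for every $r$;
\item a diffeomorphism $e$ supported in $[-2,2]^2$ with $\|e-\id\|_{C^r}=O(e^{-jN})$ for all $r$ and $j$.
\end{itemize}

Fix a smooth odd function $a$ supported in $[-2/5,2/5]$, with $a(x)=x$ for $|x|\le1/4$ and $a\ge0$ for $x\ge0$. Let $D$ be the time-one map of $a(x)a(y)$. Near the origin its flow is $(e^tx,e^{-t}y)$.

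\begin{lemma}\label{words}
There is $L(N)=e^{o(N)}$ such that each of the maps $D^{\pm1}$ and $K^\sigma$, $0\le\sigma\le\lambda$, is a product of $L(N)$ $N$-letters.
\end{lemma}
\begin{proof}
These are time-one maps of a $C^\infty$-bounded family of time dependent Hamiltonians supported in $B_{2/3}$. Fix $j$ and let $n$ be large. In this proof $O(\cdot)$ refers to every $C^r$ norm, with constants depending on $j$ and $r$. Write the given map as $g_n\cdots g_1$, with $g_i-\id=O(1/n)$ and with bounded partial products.

Suppose that $g-\id=O(\epsilon)$, where $n^{-j-1}\le\epsilon\le1/n$, and that $g$ is supported in a fixed square inside $(-1,1)^2$. By \eqref{gen}, $g=\id+\epsilon X_H+O(\epsilon^2)$, with $H=O(1)$ supported in that square. Expand $H$ in a real Fourier series in $y$ and multiply by a cutoff in $y$. This gives
$$H=\sum_{l\ge1}\varphi_{1,l}(x)\varphi_{2,l}(y).$$
We can arrange that both factors decay rapidly in $l$, in every $C^r$ norm. Indeed, divide the $l$-th Fourier coefficient by the cube root of its supremum, put this number in the other factor, and use $\|u\|_{C^r}^2\le C\|u\|_{C^0}\|u\|_{C^{2r}}$.

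The commutator $c_l$ of $\pm\sqrt\epsilon\,\varphi_{1,l}$ and $\sqrt\epsilon\,\varphi_{2,l}$, with the appropriate sign, equals $\id+\epsilon X_{\varphi_{1,l}\varphi_{2,l}}+O(\epsilon^{3/2}l^{-2})$. The terms with $l>n$ contribute less than any power of $1/n$. Hence $g=g'c_1\cdots c_n$ with $g'-\id=O(\epsilon^{3/2})$, and $g'$ is supported in a slightly larger square. After a number of steps depending only on $j$, the remainder is $O(n^{-j-1})$.

Apply this to each $g_i$, and move the remainders to the left by conjugating with the partial products. We obtain $O(n^2)$ commutators with bounded norms and one remainder $\id+O(n^{-j})$. Finally take $n=\lceil e^{N/\sqrt j}\rceil$. Let $j=j(N)$ tend to infinity so slowly that $n$ is large enough for $j$, and that all constants with $r\le j$ are at most $N$.
\end{proof}

The next lemma is where smoothness is gained. Put $\epsilon_N=N^{-3}e^{-N}$.

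\begin{lemma}\label{stretch}
For large $N$ there are $m_0,\dots,m_{8N}\in\{0,\pm1\}$, depending only on $N$, such that every $N$-letter $c$ satisfies
$$(c)_{\epsilon_N}=(e_{8N}D^{m_{8N}})\cdots(e_0D^{m_0}),$$
where the $e_j$ are supported in $B_1$ and $\|e_j-\id\|_{C^r}\le e^{-2N+o(N)}$ for every $r$.
\end{lemma}
\begin{proof}
Let $c$ be a commutator. Let $\sv,\sh$ now be the shears defined by the functions $e^{-N}\epsilon_N\varphi_i(N^3\,\cdot)$. They are $e^{-2N+o(N)}$-close to the identity in $C^r$. Put $\tilde\sv=D^{-N}\sv D^N$ and $\tilde\sh=D^N\sh D^{-N}$.

The support of $\tilde\sv$ lies in $D^{-N}\{|x|\le N^{-3}\}$. For $|x|\le1/4$ the backward flow is $\dot y=a(y)$, $\dot x=-a'(y)x$. So $|y|$ does not decrease and $xa(y)$ is constant. Since $a$ has constant sign on each half-line and $a'(0)=1$, we have $a'\ge-C|a|^{1/2}$. Therefore $\frac d{dt}|a(y)|^{-1/2}\le C$, and
$$|x(t)|\le(1+Ct)^2|x(0)|.$$
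This bound is obvious if $a(y)=0$. It follows that $\tilde\sv$ is supported in $\{|x|\le1/8\}$. A point of its support with $|y|\le1/4$ has followed the linear flow throughout. So on $[-1/8,1/8]^2$ the map $\tilde\sv$ is the vertical shear of $c$ rescaled by $\epsilon_N$. The symmetric statements hold for $\tilde\sh$.

The two supports meet only in $[-\epsilon_N,\epsilon_N]^2$. The commutator of two maps is supported in the union of the intersection of their supports with its images under the two maps. Hence $\tilde\sv\tilde\sh\tilde\sv^{-1}\tilde\sh^{-1}=(c)_{\epsilon_N}$. Writing ${}^g\!D=gDg^{-1}$, we get
$$(c)_{\epsilon_N}=D^{-N}\,({}^{\sv}\!D)^{2N}\,({}^{\sv\sh}\!D)^{-2N}\,({}^{\sv\sh\sv^{-1}}\!D)^{2N}\,(\sv\sh\sv^{-1}\sh^{-1})\,D^{-N}.$$
This is the required factorization. The exponents add up to zero. So for a letter of the second kind we can take $e_{8N}=(c)_{\epsilon_N}$ and all other $e_j=\id$.
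\end{proof}

\subsection{The smooth limit}
\begin{prop}\label{disc}
For arbitrarily small $\sigma>0$ there is a diffeomorphism $S$, supported in the interior of $\Delta$, such that all periodic points of $SF^\sigma$ in $\Delta$ are hyperbolic.
\end{prop}
\begin{proof}
\emph{Parameters.} Let $n(N)$ be the least integer with $3^{n(N)}\ge N^3L(N)$, so that $n(N)=o(N)$. Choose integers $N_k$, with $N_1$ large, such that $N_{k+1}/N_k\ge2$ tends to infinity so slowly that
$$n_k:=n(N_{k+1})=o(N_k),\qquad n_k\le N_k .$$
Put $\sigma_k=b\epsilon_{N_k}/3$ and $\ell_k=\lambda^{n_k-1}$.

\emph{Towers.} Let
$$T_k=(K^\lambda)_{\lambda^{n_k-1}}\cdots(K^\lambda)_{\lambda^2}(K^\lambda)_\lambda\,K^{\sigma_k}.$$
By Lemma \ref{block}(c) and induction, the iterates of $T_kZ^{\sigma_k}$ of order $0,\dots,3^{n_k}-1$ translate $B_{b\ell_k}$ horizontally onto disjoint discs, which we call \emph{floors}. The next iterate is $(Z)_{\ell_k}$. Identify each floor with $B_3$ by a translation and a dilation.

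Take the exponents of Lemma \ref{stretch} for $N=N_{k+1}$. Let $\Pi_k$ act on consecutive floors by $D^{m_0},\dots,D^{m_{8N}}$, repeating this list as many complete times as possible, and by the identity elsewhere. Put $S_k=\Pi_kT_k$. These maps depend only on the sequence $(N_k)$.

\emph{The map $S_k$ is a product of $(n_k+2)L(N_k)$ $N_k$-letters.} For the $n_k$ factors of $T_k$ this follows from Lemma \ref{words}, since rescaling by $e^{-o(N_k)}$ preserves letters. The map $\Pi_k$ is a row of copies of $D$ times a row of copies of $D^{-1}$. A row of copies of a commutator, on distinct floors, is a single commutator: add the translates of $\varphi_1$ and keep $\varphi_2$. A row of letters of the second kind is again such a letter. So each of the two rows needs only $L(N_k)$ letters.

\emph{Encoding $S_{k+1}$ in the $k$-th tower.} Apply Lemma \ref{stretch} to the letters of $S_{k+1}$. The number of factors is
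$$(8N_{k+1}+1)(n_{k+1}+2)L(N_{k+1})\le3^{n_k}.$$
Place them on consecutive floors, padding with trivial letters. The resulting map has the form $E_k\Pi_k$, where $E_k$ is supported in the floors and
\begin{equation}\label{small}
\|E_k-\id\|_{C^r}\le e^{-2N_{k+1}+o(N_{k+1})}.
\end{equation}
Near the center of the last floor, the return map of $E_kS_kZ^{\sigma_k}$ is a translate of
$$\big(S_{k+1}Z^{\sigma_{k+1}}\big)_{\ell_k\sigma_{k+1}}.$$
So the last floor contains a small copy $\Delta'$ of $\Delta$ of period $3^{n_k}$. By Lemma \ref{tower}, $E_kS_kZ^{\sigma_k}$ is conjugate to a map obtained from $T_kZ^{\sigma_k}$ by one more insertion and a change inside the new disc. By Lemma \ref{finite}, its periodic orbits in $\Delta$ which miss $\Delta'$ are hyperbolic.

\emph{The limit.} Composing the affine maps $\Delta\to\Delta'$ gives nested discs $\Delta=\Delta_1\supset\Delta_2\supset\cdots$. The disc $\Delta_k$ has relative size $\prod_{i<k}\ell_i\sigma_{i+1}=e^{-O(N_k)}$. Let $\hat E_k$ be $E_k$ transported to $\Delta_k$. Since $N_k=o(N_{k+1})$, the estimate \eqref{small} also holds for $\hat E_k$. Hence
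$$f_k=\hat E_k\cdots\hat E_1S_1Z^{\sigma_1}$$
converges in $C^\infty$ to a map of the form $f=SF^{\sigma_1}$.

By induction, the return map of $f_k$ to $\Delta_k$ is $E_kS_kZ^{\sigma_k}$ in the affine coordinates of $\Delta_k$. The later factors are supported inside $\Delta_{k+1}$. Thus the return time of $f$ to $\Delta_k$ is $3^{n_1+\dots+n_{k-1}}$, which tends to infinity. For any periodic orbit in $\Delta$ there is therefore a largest $k$ such that it meets $\Delta_k$. Near this orbit $f=f_k$, so the orbit is hyperbolic.
\end{proof}

\subsection{Behavior at infinity}
We now write $z=(x,p)$. Let $P$ be the time-$2\pi$ map of $\ddot x=|x|$, which describes the geodesics near an equator in Osserman's example. It is positively homogeneous, and it is $C^1$ away from $0$. An orbit visits $\{x<0\}$ at most once, and then for time $\pi$. Two maps $g,g_0$ are \emph{$\epsilon$-close} on a set if there
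$$|g(z)-g_0(z)|\le\epsilon(1+|z|),\qquad |Dg(z)-Dg_0(z)|\le\epsilon .$$

Call $z\neq0$ a \emph{checkpoint} if $x\ge|z|/2$. Along an orbit of the flow this fails at most on one interval, of length $\pi+2\,\mathrm{artanh}(1/\sqrt3)<2\pi$. So one of any two consecutive iterates of $P$ is a checkpoint. Between consecutive checkpoints the derivative is $\pm A_\tau$ with $\pi\le\tau\le4\pi$. By compactness there is $\epsilon_0>0$ with the following property.
\begin{enumerate}[label=($*$)]
\item Along an orbit in $\{|z|\ge1\}$ on which a map is $\epsilon_0$-close to $P$, one of any two consecutive points is a checkpoint. The derivatives between consecutive checkpoints lie in a fixed compact set of positive matrices.
\end{enumerate}

\begin{prop}\label{model}
For every $\epsilon>0$ there are a diffeomorphism $f$ of $\R^2$ and radii $1<R_0<R_1$ such that $f$ is $\epsilon$-close to $P$ outside $B_{R_0}$ and the following holds. Let $\mathcal R$ be an area preserving embedding of a disc containing $B_{R_1}$, equal to $f$ on $B_{R_1}$ and $\epsilon_0$-close to $P$ outside $B_{R_0}$. Then all periodic points of $\mathcal R$ are hyperbolic. Moreover, its derivative is positive along every orbit segment joining two checkpoints outside $B_{R_1}$.
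\end{prop}
\begin{proof}
The Hamiltonian of $\ddot x=|x|$ is $\rho\,\Gamma(\theta)$, where $\Gamma=-\cos2\theta$ for $|\theta|\le\pi/2$ and $\Gamma=1$ elsewhere. Let $\Gamma_1$ be a smooth $C^1$-approximation which equals $\Gamma$ near the arc $I=\{|\theta|\le\pi/3\}$. The flow of $\rho\,\Gamma_1$ is the cotangent lift of a circle flow $g_t$ with $g_t'=\Gamma_1\circ g_t/\Gamma_1$. So its time-$2\pi$ map is as close to $P$ as we like.

Choose a diffeomorphism $\Lambda\colon\R/2\pi\Z\to\R/\pi\Z$ equal to the identity near $I$, and put $\Gamma_0=-\cos(2\Lambda)/\Lambda'$. The cotangent lift of $\Lambda$ identifies $\rho\,\Gamma_0$ with the linear saddle $-us$ on the cone, where $u=(x+p)/\sqrt2$ and $s=(x-p)/\sqrt2$.

Define $H=-us$ for $\theta\in I$. On the complementary sector define $H$ by
$$\rho=H\Big(\frac{1-\nu(H)}{\Gamma_0(\theta)}+\frac{\nu(H)}{\Gamma_1(\theta)}\Big).$$
Here $\nu(h)=0$ for $h\le1$, $\nu(h)=1$ for large $h$, and $|h\nu'|+|h^2\nu''|$ is very small. The level $H=h>0$ crosses this sector in time $\int\partial_h\rho\,d\theta=C_0+C_1(h\nu)'$, for some constants $C_0,C_1$.

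Near the origin, slow down the saddle $2\pi H$ with a profile equal to $\rho^{3/2}$ near $0$. Then replace the germ $Z$ of its time-one map by $(SF^\sigma)_\sigma$ from Proposition \ref{disc}. Identify the resulting surface with $\R^2$ by an area preserving map which adds a constant to $\rho$ outside a compact set. This defines $f$. The identification is $o(1)$-close to the identity at infinity, so $f$ is $\epsilon$-close to $P$ outside some $B_{R_0}$. We take $B_{R_0}$ to contain the invariant disc $\sigma\Delta$, in which all periodic points are hyperbolic.

Consider an orbit which meets $B_{R_0}\setminus\sigma\Delta$ and is not asymptotic to $\partial(\sigma\Delta)$ in either time direction. It lies on a level $H=h$ with $h\ne0$ bounded. For large $L$, the flow takes it from $\{s=L\}$ to $\{u=L\}$ in time
$$T(h)=\log(L^2/|h|)+C_1(h\nu)'+T_1(h),$$
where $T_1$ is the delay due to slowing down. Along the linear flow $u^2+s^2=2|h|\cosh2t$, so $T_1$ is nonincreasing in $|h|$. Hence $-hT'(h)\ge1/2$.

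Near such a passage the time-$t$ map is given by $u'=L^2s^{-1}e^{t-T(h)}$ and $u's'=us=-h$. At $s=u'=L$ its derivative in the coordinates $(u,s)$ is
$$\begin{pmatrix}L^2T'&-(1+hT')\\ 1+hT'&-hL^{-2}(2+hT')\end{pmatrix}
=L^2T'\left(\begin{pmatrix}1&0\\0&0\end{pmatrix}+O(L^{-2})\right).$$
In the coordinates $(x,p)$ the last constant matrix has all entries $1/2$. So for large $L$ the derivative of $f$ is positive from the last iterate before $\{s=L\}$ to the first iterate after $\{u=L\}$. Both iterates are checkpoints. Choose $R_1$ so that all these passages lie in $B_{R_1}$.

A periodic orbit of $\mathcal R$ outside $\sigma\Delta$, or a segment as in the statement, now splits into such passages and steps covered by $(*)$.
\end{proof}

\section{Return maps via potentials}\label{secpot}
The solution of $\ddot x=-\omega^2x$ with initial value $z$ is $z\cdot\be(t)$, where $\be(t)=(\cos\omega t,\omega^{-1}\sin\omega t)$. Note that $\det(\be,\dot\be)=1$. Fix $\chi\in C_c^\infty(0,2\pi/\omega)$ with $\sum_j\chi(t+j\pi/\omega)=1$. For $u\in C^\infty_c(\R^2)$ and a function $X(t,w)$ close to $w\cdot\be(t)$, put
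\begin{equation}\label{Q}
Q_Xu(t,x)=\frac{\chi(t)}{4\pi^2}\int_\R\int_{\R^2}|\sigma|\,e^{i\sigma(x-X(t,w))}u(w)\,dw\,d\sigma .
\end{equation}
Write $Q_0$ when $X=w\cdot\be(t)$. The substitution $\xi=\sigma\be(t)$ gives the Radon inversion formula
\begin{equation}\label{radon}
\int Q_0u\big(t,z\cdot\be(t)\big)\,dt=u(z).
\end{equation}

\subsection{Approximate realization of large maps}
\begin{prop}\label{approx}
Let $G$ be a compactly supported area preserving diffeomorphism of $\R^2$, and let $r\ge1$. There are $m\geq 1$ and $V\in C_c^\infty((0,2\pi m)\times\R)$ such that the time-$2\pi m$ map of $\frac12(p^2+x^2)+V(t,x)$ is arbitrarily close to $G$ in the $C^r$ norm, uniformly on $\R^2$.
\end{prop}
\begin{proof}
Take $\omega=1$, and let $u_\tau$, $0\le\tau\le1$, be a compactly supported Hamiltonian generating $G$. The function $Q_0u_\tau$ and all its $x$-derivatives tend to zero uniformly as $|x|\to\infty$. Cut it off at large $|x|$ to obtain $V_\tau$. By \eqref{radon}, $\tilde u_\tau(z)=\int V_\tau(t,z\cdot\be(t))\,dt$ is uniformly $C^{r+2}$-close to $u_\tau$.

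Put $V(t+2\pi j,x)=V_{j/m}(t,x)/m$ for $0\le t\le 2\pi$ and $0\le j<m$. In the rotating frame the Hamiltonian is $V(t,z\cdot\be(t))$, and all its $z$-derivatives are uniformly $O(1/m)$. So the map of the $j$-th period is $\id+m^{-1}X_{\tilde u_{j/m}}+O(m^{-2})$. As $m\to\infty$, the product converges uniformly in $C^r$ to the time-one map of $\tilde u_\tau$.
\end{proof}

\subsection{Exact realization of small maps}
Let $\Phi_{\delta,W}$ be the time-one map of
\begin{equation}\label{HdW}
H_{\delta,W}=\frac{p^2}{1+\sqrt{1-\delta^2p^2}}+\big(2\pi^2x^2+W(t,x)\big)\sqrt{1-\delta^2p^2}.
\end{equation}
This Hamiltonian will describe geodesics in a strip of width of order $\delta$. Note that $\Phi_{0,0}=\id$.

We use the Nash--Moser theorem in the following form \cite[Theorem III.1.1.3]{Ha}. If the derivative of a smooth tame map between tame Fr\'echet spaces has a smooth tame family of right inverses, then the map has a smooth tame local right inverse through each point.

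\begin{prop}\label{exact}
For every $R$ there is $R'$ with the following property. Let $\Psi\colon B_{R+2}\to\R^2$ be an area preserving embedding, and let $(\delta,\Psi)$ be sufficiently close to $(0,\id)$ in the $C^\infty$ topology. Then there is $W\in C^\infty_c((0,1)\times(-R',R'))$ with $\Phi_{\delta,W}=\Psi$ on $B_R$. The orbits starting in $B_{R+3}$ stay in $\{|x|<R'\}$, and $W\to0$ in $C^\infty$ as $(\delta,\Psi)\to(0,\id)$.
\end{prop}
\begin{proof}
Take $\omega=2\pi$ and $R'$ large. We look for $W$ as a fixed cutoff times an arbitrary smooth function on a large closed disc in the $(t,x)$-plane. The cutoff is $1$ on $\operatorname{supp}\chi\times[-R'+1,R'-1]$.

For $(\delta,W)$ near zero and $w\in B_{R+3}$, there is a unique nearby orbit $z(t)=(X(t,w),p(t,w))$ with $z(0)+z(1)=2w$. Close it by a straight chord and put
$$S_{\delta,W}(w)=\int_0^1H_{\delta,W}\,dt-\oint p\,dx .$$
The first variation formula shows that $S_{\delta,W}$ generates $\Phi_{\delta,W}$ in the sense of \eqref{gen}. It also shows that the derivative with respect to $W$ is
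$$T\dot W(w)=\int_0^1 q(t,w)\,\dot W\big(t,X(t,w)\big)\,dt,\qquad q=\sqrt{1-\delta^2p(t,w)^2}.$$
The map $(\delta,W)\mapsto(\delta,S_{\delta,W}|_{B_{R+1}})$ is smooth tame, being built from flows, compositions, inverses of diffeomorphisms and integrals. It suffices to find a smooth tame right inverse of $T$.

The operator $Q_X$ is smooth tame in $(X,u)$, for $u$ supported in $B_{R+2}$. Indeed, it pushes $u$ forward by the submersion $X(t,\cdot)$ and then applies a multiple of $|D_x|$. Write
$$X(t,w)-X(t,w')=(w-w')\cdot\Xi(t,w,w'),$$
where $\Xi$ is the mean of $\nabla_wX$ over the segment and is close to $\be(t)$. Substituting $\xi=\sigma\Xi$ in \eqref{Q} gives $TQ_X=\mathrm{Op}(\mathfrak a)$, where
$$\mathrm{Op}(\mathfrak a)u(w)=\frac1{4\pi^2}\iint e^{i(w-w')\cdot\xi}\,\mathfrak a\Big(w,w',\frac\xi{|\xi|}\Big)u(w')\,dw'd\xi,\qquad
\mathfrak a=\sum_{t:\ \Xi\parallel\xi}\frac{\chi\,q}{\det(\Xi,\partial_t\Xi)}.$$
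The argument of $\Xi$ has positive $t$-derivative. So $\mathfrak a$ is smooth and is a smooth tame function of $(\delta,W)$. It equals $1$ at $(0,0)$.

Let $\zeta$ be a cutoff supported in $B_{R+2}$ and equal to $1$ on $B_{R+1}$. Put $\mathfrak b=\zeta(w)(\mathfrak a-1)\zeta(w')$. A Fourier expansion in the five variables of $\mathfrak b$ writes $\mathrm{Op}(\mathfrak b)$ as a superposition of unitary operators, and gives $\|\mathrm{Op}(\mathfrak b)\|_{L^2\to L^2}\le C\|\mathfrak b\|_{C^6}$. So $I+\mathrm{Op}(\mathfrak b)$ is invertible on $L^2$ for $(\delta,W)$ near zero. Moreover,
$$[\partial_j,\mathrm{Op}(\mathfrak b)]=\mathrm{Op}\big((\partial_{w_j}+\partial_{w'_j})\mathfrak b\big).$$
If $u+\mathrm{Op}(\mathfrak b)u=h$, differentiation yields
$$\|u\|_{H^s}\le C_s\Big(\|h\|_{H^s}+\sum_{j=1}^s\|\mathfrak b\|_{C^{6+j}}\|u\|_{H^{s-j}}\Big).$$
By interpolation, each term of the sum is at most $C_s(\|\mathfrak b\|_{C^7}\|u\|_{H^{s-1}}+\|\mathfrak b\|_{C^{s+6}}\|u\|_{L^2})$. For $\|\mathfrak b\|_{C^7}$ small, induction on $s$ gives the tame estimate
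$$\|u\|_{H^s}\le C_s\big(\|h\|_{H^s}+\|\mathfrak b\|_{C^{s+6}}\|h\|_{L^2}\big).$$
The resolvent identity then shows that the inverse is smooth tame.

Given $h$ on $B_{R+1}$, extend it with support in $B_{R+2}$ by a fixed tame extension operator, and solve for $u$. On $B_{R+1}$ we have $h=\mathrm{Op}(\mathfrak a)(\zeta u)=TQ_X(\zeta u)$. This is the desired right inverse. The Nash--Moser theorem now gives $W$ such that $S_{\delta,W}$ is the generating function of $\Psi$ on $B_{R+1}$.
\end{proof}

\section{Surfaces with only hyperbolic closed geodesics}\label{secmetric}
\subsection{A surface with three lunes}\label{seclune}
Fix $m\ge1$ and put $\alpha=(2m+1)\pi$. We use two small parameters, first $\beta$ and then $\mu\ll\beta$. The symbol $o(1)$ refers to $\mu\to0$ with $m$ and $\beta$ fixed.

On $(0,\pi)\times\R$ consider the metric
\begin{equation}\label{lune}
e^{2\mu\phi}\big(d\vartheta^2+\sin^2\vartheta\,d\theta^2\big),\qquad \phi=\zeta(\vartheta)(\alpha^2-\theta^2).
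\end{equation}
Here $\zeta\ge0$ is smooth, supported in $[\pi/4,3\pi/4]$, symmetric about $\pi/2$, and of integral $1$. We add the two \emph{poles} $\vartheta=0,\pi$. Along a unit speed geodesic, the angular momentum $c=e^{2\mu\phi}\sin^2\vartheta\;\dot\theta$ satisfies
\begin{equation}\label{cdot}
\dot c=-2\mu\,\zeta(\vartheta)\,\theta .
\end{equation}
A geodesic with small $c>0$ runs close to a meridian, turns by about $\pi$ around a pole, and runs back close to another meridian. We call its points of closest approach to the poles \emph{apexes}.

\emph{The closed geodesic $E$.} Start perpendicularly to $\{\vartheta=\pi/2\}$ at a longitude $\theta_0$ near $-\alpha/2$. By \eqref{cdot}, $c$ becomes positive and does not decrease while $\theta<0$. The $(m+1)$-st apex has longitude $\theta_0+\alpha/2+O(\mu)$, so we can choose $\theta_0$ to make it $0$. The reflections in $\{\theta=0\}$ and $\{\vartheta=\pi/2\}$ then complete this arc to a closed geodesic $E$.

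Let $E_-$ and $E_+$ be the arcs of $E$, from apex to apex, near the meridians $\theta=-\alpha/2$ and $\theta=\alpha/2$. We call them \emph{mirrors}. They have equal length $\pi+O(\mu)$. Their four endpoints are at the same distance $d$ from the poles, with $d$ of order $\mu$, and $E$ comes no closer to the poles. The other two arcs of $E$ have length $2\pi m+O(\mu)$.

The mirrors and the four meridian segments joining their endpoints to the poles bound a hexagon. Its angles at the endpoints of the mirrors are $3\pi/2$. As $\mu\to0$ it tends to the round lune $|\theta|\le\alpha/2$.

\emph{Gluing.} Let $M$ be a closed connected surface, and let $M_0$ be $M$ with three open discs removed. Give $M_0$ a metric of curvature $-1$, depending continuously on $\mu$, whose boundary circles are geodesics of length $2|E_-|$. Near a boundary circle it reads $dx^2+\cosh^2x\,dt^2$.

Mark two antipodal points on each boundary circle. Using a cutoff at scale $\beta$, replace $\cosh x$ by $\cos x$ within distance $2\beta$ of the marked points, with no change beyond distance $3\beta$. The boundary remains geodesic, and the curvature is bounded independently of $\beta$.

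From each marked point cut a slit of length $d$, perpendicular to the boundary. Glue a copy of the hexagon into each boundary component, the mirrors to the two half-circles and the meridian segments to the banks of the slits. The result is homeomorphic to $M$. At the ends of the mirrors the total angle is $3\pi/2+\pi/2=2\pi$. The disc of radius $\beta$ about each pole is a cone of curvature $1$ and angle $2\pi w_0$, where $w_0=m+1+O(\mu)$. We call these the \emph{polar discs}.

\emph{Smoothing the poles.} In each polar disc use the metric
$$w(\vartheta)^2d\vartheta^2+\sin^2\vartheta\,d\theta^2,\qquad\theta\in\R/2\pi w_0\Z,$$
with $\vartheta$ measured from the pole. Here $w$ is smooth and nonincreasing, $w=w_0$ near $0$, and $w=1$ for $\vartheta\ge d/4$. This metric is smooth at the pole. We call the discs $\vartheta\le d/4$ \emph{scatterers}.

Denote the resulting metric on $M$ by $g_*$. We use Fermi coordinates as charts along the seams. Then $g_*$ is $C^{1,1}$, and it is smooth except along the mirrors outside the polar discs. Let $\Sigma$ be the union of the three hexagons and the six scatterers.

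\subsection{Geodesics away from $E$}
A \emph{half-turn} is a geodesic arc of \eqref{lune} between consecutive apexes, with $|c|\le2\beta$, which crosses $\{\vartheta=\pi/2\}$ at $|\theta|\le\alpha/2+1$. When a geodesic crosses a scatterer, we prolong its incoming and outgoing great circles to their apexes. The \emph{matrix of the scatterer} relates $(J,\dot J)$ at these two apexes.

\begin{lemma}\label{halfturn}
The matrix of a scatterer is nonnegative. If $\beta$ and then $\mu$ are small, the transfer matrix of every half-turn is positive.
\end{lemma}
\begin{proof}
Label a half great circle, from apex to apex, by $c$ and the longitude $\theta$ of its midpoint. A variation $(\delta\theta,\delta c)$ gives the Jacobi field
$$J(s)=\pm\Big(\sqrt{1-c^2}\;\delta\theta\,\sin s-\frac{\delta c}{\sqrt{1-c^2}}\cos s\Big),\qquad0\le s\le\pi .$$
So at either end $(J,\dot J)$ equals $(-\delta c,\delta\theta)$, up to an overall sign and positive diagonal factors. It suffices to check signs in the coordinates $(-c,\theta)$.

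A passage around a pole acts by $(\theta,c)\mapsto(\theta+\Theta(c),c)$. By Clairaut's integral, $d\theta/d\vartheta$ is $w$ times its value for the great circle with the same $c$. Hence, for $c>0$,
$$\Theta(c)=\int_{-\pi/2}^{\pi/2}w\Big(\arctan\frac{c}{\sqrt{1-c^2}\,\cos\varphi}\Big)d\varphi ,$$
and $\Theta'\le0$. The same inequality holds for $c\le0$ by symmetry and continuity. This proves the first assertion.

Let $\bar\phi(\theta,c)$ be the integral of $\phi$ over the half great circle. The labels are symplectic coordinates. By first order perturbation theory, a half-turn changes the label of the osculating great circle by
$$(\theta,c)\mapsto\big(\theta-\mu\bar\phi_c,\ c+\mu\bar\phi_\theta\big)+O(\mu^2),$$
with the error estimated in $C^1$. Where $\zeta\neq0$, the half great circle has longitude $\theta\mp c\cot\vartheta+O(c^3)$ and length element $(1-c^2/\sin^2\vartheta)^{-1/2}d\vartheta$. At $c=0$ we therefore have
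$$\bar\phi_{\theta\theta}=-2,\qquad \bar\phi_{cc}=\int\zeta(\vartheta)\,\frac{\alpha^2-\theta^2-2\cos^2\vartheta}{\sin^2\vartheta}\,d\vartheta>0 .$$
These signs persist for small $|c|$. So in the coordinates $(-c,\theta)$ both off-diagonal entries of the derivative are positive, and the diagonal entries are close to $1$.
\end{proof}

A \emph{visit} is a maximal time interval which a geodesic spends in $\Sigma$. A visit with an endpoint outside the polar discs is called a \emph{traversal}. We disregard $E$ itself.

\begin{lemma}\label{traversal}
A traversal goes from one mirror to the opposite one, misses the scatterers, and lasts $\alpha+o(1)$. Its transfer matrix is $-I+o(1)$. If it begins with values $(\vartheta,\dot\vartheta)$, it ends with values $(\pi-\vartheta,-\dot\vartheta)+o(1)$.
\end{lemma}
\begin{proof}
By symmetry and time reversal, suppose that it begins on $E_-$ outside the polar discs, at an angle $\iota\in(0,\pi/2]$ with $\dot E$. If $\iota$ is bounded below, the claim follows by continuity from $\mu=0$, where a great circle gains longitude $\pi$ in time $\pi$. It remains to treat the case where $\iota$ and $\mu$ both tend to zero.

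Take sectors of width $1$ around the meridians $\theta_0+j\pi$, $0\le j\le2m+1$. Join consecutive sectors through a smooth round disc centered at the pole which $E$ passes between them, so that they are opposite sectors of that disc. This auxiliary smooth surface has curvature $1+O(\mu)$ and contains a strip of fixed width around the arc of $E$. In it, our geodesic has signed distance $\iota(\sin s+o(1))$ from $E$ at time $s$.

At the apexes of $E$ we have $|\sin s|\ge\beta/2$, with alternating signs. The side of $E$ on which the pole lies also alternates. At the first apex the geodesic and the pole are on opposite sides of $E$, so this is true at every apex. Thus the geodesic passes each pole on the same side as $E$, at distance at least $d/2$. It is therefore a geodesic of the hexagon which misses the scatterers, and it leaves through $E_+$ at time $\alpha+o(1)$.
\end{proof}

Fix $\tau_0\in(0,1/10)$, independent of $\beta$ and $\mu$, with two properties in the uncut surface $M_0$. First, no interior geodesic arc of length at most $2\tau_0$ has both ends on the boundary. Second, the $4\tau_0$-neighborhoods of the marked points are disjoint convex half-discs, in which smaller metric discs are strictly convex.

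\begin{prop}\label{outside}
Let $\beta$ and then $\mu$ be small. Let $\mathcal N$ be a neighborhood of the set of directions tangent to the three copies of $E$. Let $g_\delta$ be metrics, bounded in $C^{1,1}$, which are $O(\delta)$-close to $g_*$ in $C^1$ and agree with $g_*$ outside the $O(\delta)$-neighborhood of these curves. For small $\delta$ the following holds for geodesics of $g_\delta$ which avoid $\mathcal N$.
\begin{enumerate}[label=(\alph*)]
\item A segment whose initial and final arcs of length $\tau_0$ lie outside $\Sigma$ has positive transfer matrix.
\item Every closed geodesic is hyperbolic.
\end{enumerate}
\end{prop}
\begin{proof}
Such geodesics cross $E$ at angles bounded below. In a bounded time interval they spend time $O(\delta)$ where $g_\delta\ne g_*$. So segments of bounded length and their transfer matrices converge uniformly to those of $g_*$, and the scatterers are unchanged. Lemmas \ref{halfturn} and \ref{traversal} and the properties of $\tau_0$ concern only segments of bounded length. By compactness they remain valid for these geodesics when $\delta$ is small.

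Call an interval spent outside $\Sigma$ a \emph{gap}, and call it \emph{short} if its length is less than $\tau_0$. Any part of a gap of length $\tau\le2\tau_0$ has transfer matrix $A_\tau+O(\beta)$. A short gap cannot join two points of mirrors. If both of its ends lie in polar discs, it stays in one polar disc, by convexity.

We claim that a traversal cannot have short gaps on both sides. Otherwise the far ends of both gaps lie on slits or scatterers, hence within $O(\mu)$ of a pole. The ends of the traversal are at distance at least $\beta/2$ from the poles. So the traversal begins moving almost radially away from the nearest pole, and ends moving almost radially towards the nearest pole. This contradicts the last assertion of Lemma \ref{traversal}.

Consider the part of the geodesic between two consecutive long gaps. By the claim, only its first and last visits can be traversals. Remove those which are, together with the adjacent short gaps. What remains, if anything, lies in the union of $\Sigma$ and the polar discs, and it begins and ends in polar discs. On it $|c|\le2\beta$. Indeed, by \eqref{cdot} a visit on which $|c|$ reaches $3\beta/2$ follows a great circle missing the polar discs, and so is a traversal.

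The remaining part therefore consists of half-turns and passages around poles, together with an initial and a final arc. These two arcs have length $O(\beta)$ or $\pi+O(\beta)$ and curvature $1+o(1)$. By Lemmas \ref{halfturn} and \ref{traversal}, the transfer matrix between two consecutive long gaps has the form
$$\big(A_{\tau_2}+O(\beta)\big)\,Y\,\big(A_{\tau_1}+O(\beta)\big),\qquad 0\le\tau_1,\tau_2\le\tau_0,$$
with $Y$ nonnegative.

Cut each long gap into pieces of length between $\tau_0$ and $2\tau_0$, and absorb the two outer factors above into the adjacent pieces. Each piece then contributes $A_\tau+O(\beta)$ with $\tau_0\le\tau\le4\tau_0$, which is positive for small $\beta$. This proves (a). It also proves (b) for a closed geodesic which has a long gap or never meets $\Sigma$.

Any other closed geodesic has no traversal, by the claim. It is then a cyclic sequence of half-turns and passages around poles, so it is hyperbolic by Lemma \ref{halfturn}.
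\end{proof}

\subsection{Proof of Theorem \ref{main}}
\emph{Step 1: the model equation.} Take $f,R_0,R_1$ from Proposition \ref{model}, with $\epsilon\ll\epsilon_0$. Take $R'$ from Proposition \ref{exact}, with $R=R_1$. Let $\chi_+(x)$ be a smooth function equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$. Let $\chi_1(t,x)$ be a cutoff with compact support in $(-1/4,5/4)\times\R$, equal to $1$ on $[0,1]\times[-R',R']$. Put
$$U=(1-\chi_1)\,\tfrac12x^2(1-2\chi_+)+\chi_1\,2\pi^2x^2,$$
extended $2\pi$-periodically in $t$. Let $P_U^t$ be the flow of $\frac12p^2+U$ from time $0$, and let $P_U=P_U^{2\pi}$.

The following observation will be used several times. An orbit with large $|z|$ spends time $O(1/|z|)$ in any fixed strip $|x|\le C$. After division by $|z|$ it is uniformly close to a solution of the homogeneous equation, here $\ddot x=|x|$. Such a solution has only simple zeros, so the coefficients of the two linearized equations are close in $L^1$. In particular $P_U$ is arbitrarily close to $P$ near infinity.

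Thus $P_U^{-1}f$ is close to the identity near infinity, with an error which tends to zero with $\epsilon$. It has a generating function there, because it is an area preserving diffeomorphism of the whole plane. Subtract a constant from this function and cut it off in an annulus $L\le|z|\le2L$ with $L$ large. We obtain a compactly supported $G$ such that
\begin{equation}\label{target}
P_UG=f\ \text{ on }B_{R_1+3},\qquad P_UG\text{ is }\tfrac12\epsilon_0\text{-close to }P\text{ outside }B_{R_0}.
\end{equation}
The map $P_UG$ is obtained by interrupting the flow at time $\pi/2$ to apply the compactly supported map $G'=P_U^{\pi/2}G(P_U^{\pi/2})^{-1}$. By Proposition \ref{approx}, choose $m$ and $V$ which approximate $G'$. The accuracy needed below depends only on $f$, $U$ and $G$.

\emph{Step 2: the metric.} Construct $g_*$ with this $m$. We modify it in the same way along each copy of $E$. Use Fermi coordinates $(t,x)$ along $E$, with $t=0$ at the midpoint of $E_-$ and with $x>0$ on the side of $M_0$ along both mirrors. Then $g_*=dx^2+Y_\pm^2dt^2$ for $\pm x\ge0$, where
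$$Y_\pm=1-\tfrac12K_\pm(t)x^2+O(x^3)$$
are smooth. We have $Y_+=Y_-$ except along the mirrors outside the polar discs, and $E$ has no self-intersections there. Moreover $K_-=1+O(\mu)$. Along the mirrors $K_+=-1$, except within $O(\beta)$ of their ends.

For small $\delta>0$ replace $Y_\pm$ by
$$Y=(1-\chi_1)\big(Y_-+\chi_+(Y_+-Y_-)\big)+\chi_1(1-2\pi^2x^2)-\delta^2W,$$
where $\chi_+$, $\chi_1$ and $W$ are evaluated at $x/\delta$. The function $W$ will be chosen in Step 3. Then multiply the metric by $n^2$, where
$$n=1-\delta^2\sum V(t-t_1,x/\delta).$$
Here $t_1$ is the time at which $E_-$ ends, and the sum is over the branches of $E$ near the given point. The resulting metric $g_\delta$ is smooth on $M$. For $\|W\|_{C^2}\le1$ it satisfies the hypotheses of Proposition \ref{outside}, uniformly in $W$.

\emph{Step 3: the return map.} Geodesics near $E$ are graphs over $t$ and solve Hamilton's equations for $-Y\sqrt{n^2-p^2}$. Substitute $(x,p)=\delta z$, add $1$ to the Hamiltonian and divide it by $\delta^2$. For $0\le t\le1$, in the rescaled strip $|x|\le R'$, the result is exactly \eqref{HdW}.

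Write the rescaled return map to the section $t=0$ as $\mathcal R=\mathcal R_2\mathcal R_1$, where $\mathcal R_1$ is the transition from $t=0$ to $t=1$. The map $\mathcal R_2$ does not depend on $W$. Write $P_UG=\mathcal R_2^0\mathcal R_1^0$ in the same way.

We claim that $\mathcal R_2$ can be made arbitrarily close to $\mathcal R_2^0$ in two senses: in any $C^r$ norm on any fixed disc, and in the sense of $\epsilon$-closeness on $|z|\le C\delta_1/\delta$, where $C$ is a fixed constant. For this we choose $V$, then $\beta$, $\mu$, $\delta_1$ and finally $\delta$.

First let $\delta\to0$. On compact sets the rescaled Hamiltonian converges, with all its $z$-derivatives and in $L^1$ with respect to $t$, to $\frac12p^2+\tilde U$. For $W=0$,
$$\tilde U=(1-\chi_1)\,\tfrac12x^2\big(K_-+\chi_+(K_+-K_-)\big)+\chi_1\,2\pi^2x^2+V(t-t_1,x).$$
The other branches of $E$ do not contribute to the limit. They cross the given branch transversally, so their terms have bounded $z$-derivatives and are supported in a set of times of measure $O(\delta)$. Hence the flows converge in $C^\infty$ on compact sets.

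Next consider an orbit with $R_2\le|z|\le C\delta_1/\delta$. It meets the region where $g_\delta\ne g_*$ for a time $O(1/R_2)+O(\delta)$, and the curvature there is bounded. By the observation in Step 1, for $R_2$ large and $\delta_1$ small, both the geodesic flow and the flow of $\tilde U$ are close in this range to the flow of $\ddot x=-K_{\operatorname{sgn}x}(t)\,x$. So they are close to each other in both senses.

Now let $\beta,\mu\to0$. Along the mirrors $\tilde U$ tends to $U$. Along the two other arcs of $E$, whose lengths tend to $2\pi m$, it tends to $\frac12x^2+V$ and to $\frac12x^2$ respectively. The convergence is in $L^1$ with respect to $t$, and the same observation handles large $|z|$. The first of these arcs contributes our approximation of $G'$, and the second contributes the identity. This proves the claim.

On $B_{R_1+3}$ we have $\mathcal R_1^0=\id$, and so $\mathcal R_2^0=f$ there by \eqref{target}. Hence $\Psi=\mathcal R_2^{-1}f$ is as close to the identity on $B_{R_1+2}$ as we wish. Proposition \ref{exact} gives an arbitrarily small $W$ with $\mathcal R_1=\Psi$ on $B_{R_1}$. By the argument just given, $\mathcal R_1$ is close to $\mathcal R_1^0$ on $|z|\le\delta_1/\delta$. The maps $\mathcal R_i^0$ are smooth and asymptotic to homogeneous $C^1$ maps, so closeness passes to the composition. We conclude that
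$$\mathcal R=f\ \text{ on }B_{R_1},\qquad \mathcal R\text{ is }\epsilon_0\text{-close to }P\text{ for }R_0\le|z|\le\delta_1/\delta .$$
Thus Proposition \ref{model} applies to $\mathcal R$.

\emph{Step 4: the closed geodesics.} The geodesic flows of the $g_\delta$ are uniformly Lipschitz. So we can fix $\mathcal N$, independently of small $\delta$, with the following property. A geodesic which meets $\mathcal N$ follows a copy of $E$, in one of the two directions, and crosses the section in $|z|\le\delta_1/\delta$ at least ten times before and ten times after. We take $\delta$ small enough for Proposition \ref{outside} with this $\mathcal N$.

Let $\gamma$ be a closed geodesic of $g_\delta$. If it avoids $\mathcal N$, it is hyperbolic by Proposition \ref{outside}(b). If it or its reverse is a periodic orbit of $\mathcal R$ in $|z|\le\delta_1/\delta$, it is hyperbolic by Proposition \ref{model}.

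Otherwise each passage through $\mathcal N$ belongs to a finite maximal run of consecutive crossings in $|z|\le\delta_1/\delta$. The first and last few crossings of a run have $|z|$ comparable to $\delta_1/\delta$, so they lie outside $B_{R_1}$. By $(*)$ we can cut $\gamma$ at a checkpoint among the first two crossings and at a checkpoint among the last two.

Between these two cuts the derivative of $\mathcal R$ is positive, by Proposition \ref{model}. At the cuts, the variations of $(x,p)$ and the pair $(J,\dot J)$ are related by matrices $I+O(\delta_1)$. These are absorbed by the first and last steps, which lie in the compact set of $(*)$. So the transfer matrix between the cuts is positive. The same holds for a run along the reverse of $E$.

The remaining segments of $\gamma$ avoid $\mathcal N$. They begin and end at checkpoints in the middle of a mirror, so they have $x>0$, and lie outside $\Sigma$, for time $\tau_0$ at both ends. By Proposition \ref{outside}(a) their transfer matrices are positive. The linearized Poincar\'e map of $\gamma$ is therefore a product of positive matrices, and $\gamma$ is hyperbolic. \qed

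\end{document}
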